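\documentclass{article}
\usepackage{amssymb,amsthm,amsmath}

\title{Compactly supported twists along exotic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Symp}{\mathit{Symp}}
\newcommand{\Diff}{\mathit{Diff}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\rot}{\mathit{rot}}
\newcommand{\scrA}{\mathcal{A}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\maketitle
\begin{abstract}
The cotangent bundle of any exotic sphere of dimension other than four has a compactly supported symplectic automorphism of infinite order up to isotopy. This automorphism plays the role of an even power of a Dehn twist, and comes from a positive loop of contactomorphisms at infinity. In even dimensions, the eighth power can always be realized. In odd dimensions, the power needed is unbounded.
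\end{abstract}

\section{Introduction}

Let $L$ be a closed connected $n$-manifold, $M = T^*L$, and $\Symp^c(M)$ the group of compactly supported symplectic automorphisms. Fix a cotangent fibre $F$, with Legendrian sphere at infinity $K \subset S^*L$. Then $\Symp^c(M)$ lies in the larger group $\Symp^K(M)$, whose elements only have to be of contact type at infinity and to preserve $K$ with its orientation. When $L$ is an exotic sphere, Seidel \cite{exotic} found an element of infinite order in $\pi_0(\Symp^K(M))$. He also described an obstruction to making it compactly supported, and left that obstruction undetermined \cite[Remarks 9.2 and 10.2]{exotic}.

\begin{theorem} \label{th:main}
Let $L$ be an exotic $n$-sphere, $n \neq 4$. Then $\pi_0(\Symp^c(M))$ has an element of infinite order, whose image in $\pi_0(\Symp^K(M))$ also has infinite order.
\end{theorem}

Only $n \geq 7$ is at issue, and we assume this throughout. The construction works more generally. Call a Riemannian manifold {\em Zoll} if all its geodesics are simple closed curves of the same length. Spheres and projective spaces are examples.

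\begin{theorem} \label{th:zoll}
Let $L = Q \# \Sigma$, where $Q$ is Zoll and $\Sigma$ is a homotopy sphere. Then $S^*L$ admits a positive loop of contactomorphisms, and the conclusion of Theorem \ref{th:main} holds for $T^*L$.
\end{theorem}

A positive loop forces the universal cover of $L$ to have the cohomology ring of a compact rank one symmetric space \cite{fls,dahinden}. Theorem \ref{th:zoll} shows that it does not distinguish $S^n$ from the exotic spheres. In another direction, Abouzaid and Smith \cite{as} proved that for a homology sphere with nontrivial fundamental group, no nonzero power of the algebraic twist comes from $\Symp^c(M)$.

It is natural to ask which powers of the twist occur. Let $L$ be a homotopy sphere. Each $\phi \in \Symp^K(M)$ has a canonical grading $\phi^\sharp$, trivial at infinity along $F$. By the classification of nearby Lagrangians \cite{fss,abouzaid}, $\phi^\sharp(L)$ is isomorphic to a shift $L[s(\phi)]$ in the Fukaya category. This defines a homomorphism $s: \pi_0(\Symp^K(M)) \rightarrow \bZ$. For the Dehn twist on $T^*S^n$, one has $s(\tau^{-2k}) = k(2n-2)$. We therefore define
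\begin{equation}
k(L) = \min \{ k>0 \,:\, s(\phi) = k(2n-2) \text{ for some } \phi \in \Symp^c(M)\}.
\end{equation}
Write $\Theta_n$ for the group of homotopy $n$-spheres, and $bP_{n+1}$ for the subgroup of those which bound parallelizable manifolds.

\begin{theorem} \label{th:power}
Let $m$ be the order of $[L] \in \Theta_n$.

(i) Suppose that $n$ is even. Then $k(L)$ divides $4$, and $k(L) = 1$ if $m$ is odd.

(ii) Suppose that $n$ is odd. Then $k(L)$ divides $m^2$ if $m$ is odd, and $4m^2$ if $m$ is even. In the other direction, $8k(L)[L] \in bP_{n+1}$.
\end{theorem}

For even $n$, Porcelli and Smith \cite[Section 2.2]{ps} showed that the twist itself is not geometric unless $2[L] = 0$ (see also \cite[Section 2.3]{ps2}). Hence (i) is optimal for exotic spheres of odd order. By (ii), $k(L)$ is unbounded in odd dimensions (Remark \ref{th:unbounded}), so the passage to a power in Theorem \ref{th:main} cannot be avoided. We do not determine $k(L)$ exactly in general, and we have nothing to say about $n = 4$.

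The key point, proved in Section \ref{sec:dehn}, is that the commutator of the Dehn twist with any diffeomorphism of the sphere has finite order up to isotopy. We then give two constructions of loops of contactomorphisms. The one in Section \ref{sec:geodesic} proves Theorems \ref{th:main} and \ref{th:zoll}, and the one in Section \ref{sec:books} gives the better bound for even $n$. Section \ref{sec:obstruction} contains the lower bound.

{\em Sources.} The grading argument, and the idea of working both with geodesics and with Lefschetz fibrations, come from \cite{graded,exotic}. The commutators just mentioned were studied by Dimitroglou Rizell and Evans \cite{dre}, who showed that they can be nontrivial. Our local model for them resembles Milnor's plumbing pairing, which appears in a symplectic context in \cite{cks}. The lower bound is an application of the theorems of \cite{as,ps}, and is modelled on the even-dimensional argument in \cite{ps}.

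\section{Loops of contactomorphisms}

All families of maps are smooth, and a compactly supported family has its supports in a fixed compact set. We write $[g,h] = ghg^{-1}h^{-1}$. Signs are such that the Hamiltonian $|p|$ on a cotangent bundle generates the geodesic flow, which is the Reeb flow.

Suppose that $H^1(L) = 0$, and let $(\psi_t)_{0 \leq t \leq 1}$ be a loop of contactomorphisms of $(S^*L,\xi)$ based at the identity. The tangent spaces to the fibres of $S^*L \rightarrow L$ determine a trivialization of $(\det_{\bC} \xi)^{\otimes 2}$, which is the only one up to homotopy. The {\em Maslov index} $I(\psi)$ is the winding number of $\det^2 (D\psi_t|\xi)$ along any orbit. For a periodic geodesic flow, it is the number of conjugate points in one period, counted with multiplicity. In particular it is positive, and equals $2n-2$ for the round $S^n$ (compare \cite[Lemma 6.2]{exotic}).

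\begin{lemma} \label{th:loop}
There is a $\phi \in \Symp^c(M)$ with $\phi^\sharp(L) = L[I(\psi)]$. If $I(\psi) \neq 0$, it has infinite order in $\pi_0(\Symp^K(M))$.
\end{lemma}

\begin{proof}
Extend $\psi_t$ homogeneously to $M \setminus L$, and cut off the generating Hamiltonian near $L$. The time one map $\phi$ is the identity both near $L$ and at infinity. The grading it inherits from the isotopy is trivial near $L$, and is the shift $[-I(\psi)]$ at infinity. This gives the formula for $\phi^\sharp(L)$. If $\phi^j$ is isotopic to the identity in $\Symp^K(M)$, then $\HF^*(L,L;\bZ/2) \cong H^*(L;\bZ/2)$ is invariant under the shift by $jI(\psi)$. Hence $jI(\psi) = 0$. This is the argument of \cite[Lemma 4.2]{exotic}.
\end{proof}

\section{The Dehn twist\label{sec:dehn}}

Set $d = n-1$ and $P = T^*S^d$, with points $(x,p)$ and canonical one-form $\lambda$. Let $G = \Symp^c(P)$, and let $\tilde{G}$ be the group of symplectic automorphisms which preserve $\lambda$ outside a compact subset. We identify diffeomorphisms of $S^d$ with their cotangent lifts, which lie in $\tilde{G}$. An example is the antipodal map $a$.

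Fix a function $\kappa$ with $\kappa = 0$ on $[0,1]$, $\kappa''>0$ on $(1,2)$, and $\kappa' = 1$ on $[2,\infty)$. For any metric $h$ on $S^d$, let $\psi^h$ be the time $\pi$ map of the Hamiltonian $\kappa(|p|_h)$. When $h$ is the round metric,
\begin{equation} \label{eq:tau}
\tau = a\,(\psi^h)^{-1} \in G
\end{equation}
is the Dehn twist. It moves $(x,p)$ along its geodesic by the distance $\pi(1-\kappa'(|p|))$.

We will use the following elementary fact. If $A$ and $B$ are bijections whose supports intersect in $Z$, then
\begin{equation} \label{eq:support}
[A,B] \text{ is supported in } Z \cup A(Z) \cup B(Z).
\end{equation}

Call $g \in \Diff^c(\bR^d)$ {\em level-preserving} if it is supported in the unit ball and preserves the coordinate $x_1$. By Cerf's theorem \cite{cerf}, every class in $\pi_0(\Diff^c(\bR^d)) \cong \pi_0(\Diff^+(S^d)) \cong \Theta_n$ has such a representative. The lift $T^*g$ then commutes with translations in $p_1$. Set $J(x,p) = (p,-x)$. A {\em model commutator} is a map
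\begin{equation} \label{eq:model}
b = [T^*g_1,\, J (T^*g_2) J^{-1}] \in \Symp^c(\bR^{2d}),
\end{equation}
where $g_1,g_2$ are level-preserving. Its support is compact by \eqref{eq:support}.

Let $U$ be either $P$ or $P \setminus S^d$. Given a germ of a symplectic embedding $\varphi: (\bR^{2d},0) \rightarrow U$, one can shrink any $b \in \Symp^c(\bR^{2d})$ by conjugating it with a dilation, and then {\em transplant} it to an element $\varphi_*b \in \Symp^c(U)$. The same can be done for compact families of germs. The space of germs is weakly equivalent to the unitary frame bundle of $U$, which is connected. Therefore the class of $\varphi_*b$ in $\pi_0(\Symp^c(U))$ is independent of $\varphi$, and is {\em invariant under conjugation by every symplectic automorphism of $U$}.

\begin{lemma} \label{th:local}
Let $v \in \Symp^c(U)$. Suppose that there are distinct cotangent fibres $F_1,F_2$ such that $F_1 \cap v(F_2)$ consists of one transverse point $y$, and that neither $y$ nor $v^{-1}(y)$ lies on the zero-section. Then any two classes in $\pi_0(\Diff^+(S^d))$ have disjointly supported representatives $f_1,f_2$ such that $[f_1,vf_2v^{-1}]$ is isotopic in $\Symp^c(U)$ to a transplanted model commutator.
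\end{lemma}

\begin{proof}
Choose oriented coordinates centered at the base point of $F_1$, in which $y = dx_1$. Do the same for $F_2$ and $v^{-1}(y)$. Take level-preserving representatives $g_1,g_2$, and set $f_i(x) = \epsilon g_i(x/\epsilon)$ in those coordinates. By translating in $p_1$, we may center the two Darboux charts at $y$ and $v^{-1}(y)$ without changing the formulae for the lifts of the $f_i$.

Now magnify both charts by $1/\epsilon$. Then $f_i$ turns into $T^*g_i$, and $v$ turns into $v_\epsilon = \epsilon^{-1}v(\epsilon\,\cdot)$. This family extends smoothly to $\epsilon = 0$, where it is a linear symplectic map $v_0$ such that $v_0(\{x = 0\})$ is transverse to $\{x = 0\}$.

By assumption, the supports of $f_1$ and $vf_2v^{-1}$ intersect only within distance $O(\epsilon)$ of $y$. By \eqref{eq:support}, their commutator is also supported within distance $O(\epsilon)$ of $y$. In the magnified chart, it is $[T^*g_1,v_\epsilon (T^*g_2) v_\epsilon^{-1}]$, and has support in a ball independent of $\epsilon$. Hence, up to isotopy, we may replace $v_\epsilon$ by $v_0$, and then deform $v_0$ through linear maps with the same transversality property.

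The space of such linear maps is homotopy equivalent to $\mathit{GL}(d,\bR)$. One component contains $J$, and the other contains $J$ composed with the sign change of $(x_d,p_d)$. Conjugation by that sign change keeps $g_2$ level-preserving, so in both cases we arrive at \eqref{eq:model}.
\end{proof}

\begin{lemma} \label{th:finite}
Let $f \in \Diff^+(S^d)$ have order $m$ up to isotopy. Set $m' = m$ if $m$ is odd, and $m' = 2m$ otherwise. Then $[f,\tau]^{m'}$ is isotopic to the identity in $G$.
\end{lemma}

\begin{proof}
Work in $\pi_0(G \rtimes \Diff^+(S^d))$, which contains $\pi_0(G)$. There, $[f,\tau] = fg$ with $g = \tau f^{-1}\tau^{-1}$, and $f^m = g^m = 1$. Lemma \ref{th:local} applies to $v = \tau$ and the fibres over two points at distance $\pi/2$. So $[f,g]$ is a transplanted class, hence central. It follows that $[f,g]^m = [f^m,g] = 1$, and that
\[
(fg)^{m'} = f^{m'}g^{m'}[f,g]^{-m'(m'-1)/2} = 1. \qedhere
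\]
\end{proof}

\section{Mapping tori}

For $\mu \in G$, let $T_\mu$ be the quotient of $\bR \times P$ by $(\theta+1,y) \sim (\theta,\mu(y))$. It carries the flow $R_t(\theta,y) = (\theta+t,y)$. Let $\scrA_\mu$ be the group of families $(g_\theta)_{\theta \in \bR}$ in $\tilde{G}$ such that $g_{\theta+1} = \mu^{-1}g_\theta\mu$, and which are independent of $\theta$ outside a compact subset of $P$. This group acts fibrewise on $T_\mu$, and the constant family $\mu^k$ acts as $R_k$. Write $\scrA_\mu^c$ for the subgroup of families in $G$. We fix a function $\nu: [0,1] \rightarrow [0,1]$ equal to $0$ near $0$ and to $1$ near $1$.

\begin{definition}
An {\em untwisting of length $k$} is a path in $\scrA_\mu$ from the identity to $\mu^k$. Its {\em boundary} is the induced loop of contactomorphisms of $S^*S^d$. It is {\em compactly supported} if it lies in $\scrA_\mu^c$.
\end{definition}

\begin{lemma} \label{th:untwist}
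Let $(g_t)$ be a path in $\tilde{G}$ from the identity to $\mu^l$, and consider the loop $\ell_t = g_t^{-1}\mu^{-1}g_t\mu$ in $G$. Suppose that $e[\ell]$ vanishes in the coinvariants of $\pi_1(G)$ under conjugation by $\mu$. Then there is an untwisting of length $el$, whose boundary is homotopic to the $e$-th iterate of that of $(g_t)$. It is compactly supported if $(g_t)$ is.
\end{lemma}

\begin{proof}
A based loop in $G$, placed on $\theta \in [0,1]$, extends uniquely to an element of $\scrA^c_\mu$. This defines a homomorphism $j: \pi_1(G) \rightarrow \pi_0(\scrA_\mu^c)$. Translation in $\theta$ shows that $j$ factors through the coinvariants. The formula
\[
g_{t,\theta} = g_t\, \ell_{1-\nu(\theta)(1-t)}, \qquad \theta \in [0,1],
\]
defines a path in $\scrA_\mu$ from a representative of $j(-[\ell])$ to $\mu^l$. Take its pointwise $e$-th power. The starting point of the resulting path can be joined to the identity inside $\scrA^c_\mu$.
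\end{proof}

\begin{lemma} \label{th:square}
If $\mu^l$ is isotopic to the identity in $G$, there is a compactly supported untwisting of length $l^2$.
\end{lemma}

\begin{proof}
Let $(g_t)$ be the isotopy. In the coinvariants, $l[\ell]$ is represented by the pointwise product of the loops $\mu^{-i}\ell\mu^i$, for $0 \leq i < l$. That product telescopes to $g_t^{-1}\mu^{-l}g_t\mu^l = [g_t^{-1},g_1^{-1}]$. The map $(t,u) \mapsto [g_t^{-1},g_u^{-1}]$, on the triangle $0 \leq t \leq u \leq 1$, is trivial on the sides $t = 0$ and $t = u$. Hence it contracts our loop, which is the third side. Now apply Lemma \ref{th:untwist} with $e = l$.
\end{proof}

Call a one-form $\beta$ on $T_\mu$ {\em admissible} if $d\beta$ restricts to $d\lambda$ on each fibre, and $\beta = \lambda$ outside a compact subset.

\begin{lemma} \label{th:gray}
Let $\beta$ be admissible, and $(\Gamma_t)$ an untwisting of length $k>0$. There is a compact $Z \subset T_\mu$ with the following property. For all large $C$, the form $\beta + Cd\theta$ is contact, and its kernel admits a loop of contactomorphisms equal to $R_{kt}\Gamma_t^{-1}$ outside $Z$. If the untwisting is compactly supported, this loop is positive.
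\end{lemma}

\begin{proof}
The maps $\Psi_t = R_{kt}\Gamma_t^{-1}$ form a loop of diffeomorphisms. They preserve $d\theta$, and the forms $\beta_{u,t} = (1-u)\beta + u\Psi_t^*\beta$ are admissible for $u \in [0,1]$. Set $\epsilon = 1/C$ and $\xi_{u,t} = \ker(\epsilon \beta_{u,t} + d\theta)$. For $\epsilon = 0$, this is the tangent bundle along the fibres. Therefore, $d\beta_{u,t}$ is nondegenerate on $\xi_{u,t}$ for all small $\epsilon \geq 0$, and $\xi_{u,t}$ is contact for small $\epsilon>0$. Gray's equation
\[
X \in \xi_{u,t}, \qquad (i_Xd\beta_{u,t} + \partial_u\beta_{u,t})\,|\,\xi_{u,t} = 0
\]
has a unique solution, which is smooth in $\epsilon \geq 0$. It vanishes outside a fixed compact set, and also for $t = 0,1$. Integrating it over $u \in [0,1]$ gives maps $\chi_t$, and $\Psi_t\chi_t$ is the desired loop.

For $\epsilon = 0$, $\chi_t$ preserves $\theta$, so $d\theta$ takes the value $k$ on the velocity of the loop. Hence, for small $\epsilon$, $\epsilon\beta + d\theta$ is positive on that velocity over any given compact set. In the compactly supported case, the loop is $R_{kt}$ elsewhere.
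\end{proof}

\section{Construction via scattering\label{sec:geodesic}}

For $f \in \Diff^+(S^d)$, let $\bR^n_f$ be obtained from $S^d \times (0,\infty)$ by adding an origin, using the chart $(x,r) \mapsto rf^{-1}(x)$. Replacing a coordinate ball in $Q$ by $\{r \leq 1\} \subset \bR^n_f$ produces $Q \# \Sigma$. Every homotopy sphere $\Sigma$ arises in this way, and its order in $\Theta_n$ is that of $f$.

Let $h$ be the round metric on $S^d$. Consider metrics $dr^2 + r^2h_r$ on $\bR^n_f$ such that
\begin{equation} \label{eq:convex}
h_r = f_*h \text{ for small $r$}, \qquad h_r = h_\infty \text{ for $r \geq 1$}, \qquad \partial_r(r^2h_r)>0.
\end{equation}
They exist for any $h_\infty$, since one can interpolate slowly in $\log r$. The last condition makes $r^2$ strictly convex, so every geodesic escapes to infinity in both directions.

Along a unit speed geodesic, follow the angular position and its conjugate momentum, $(x,p) \in P$. In the region $r \geq 1$, this point moves by the geodesic flow of $h_\infty$ with speed $|p|/r^2$, so it has a limit at each end. That limit is obtained from the value at a large radius $r = R$ by moving the distance $\arcsin(|p|/R)$, which is a Hamiltonian map of $\{|p|<R\}$. Each of the two limits therefore identifies the space of oriented geodesics symplectically with $P$. Comparing them gives the {\em scattering map} $\sigma: P \rightarrow P$.

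A geodesic with $|p|>1$ stays in the conical region, and sweeps out the total angle $\pi$. Hence $\sigma (\psi^{h_\infty})^{-1} \in G$. For Euclidean space, $\sigma = a$. From now on, fix a metric \eqref{eq:convex} with $h_\infty = h$, and set $\Phi = \sigma a$. This is supported in $\{|p| \leq 1\}$.

\begin{lemma} \label{th:scatter}
$\Phi$ is isotopic to $[f,\tau]$ in $G$.
\end{lemma}

\begin{proof}
The metrics $(1-u)f_*h + uh_r$, for $u \in [0,1]$, all satisfy \eqref{eq:convex}. The associated maps $\sigma(\psi^{h_\infty})^{-1}$ form a path in $G$. For $u = 0$, we have Euclidean space with its angular coordinate changed by $f$, so the path starts at $f\tau f^{-1}$ by \eqref{eq:tau}. It ends at $\Phi a (\psi^h)^{-1} = \Phi\tau$.
\end{proof}

Now let $Q$ be Zoll, with geodesics of length $1$, and let $L = Q \# \Sigma$ as above.

\begin{lemma} \label{th:tube}
There are $c>0$ and an admissible form $\beta$ on $T_\Phi$ such that the following holds for all large $C$. The Reeb flow of some contact form on $S^*L$ has an invariant open subset, which is strictly contactomorphic to
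\[
(\{|p|<cC\} \subset T_\Phi, \;\; \beta + Cd\theta).
\]
Outside $\{|p| \leq 1\} \subset T_\Phi$, that flow is the restriction of a $C$-periodic Reeb flow on $S^*Q$. The latter is conjugate, by a contact isotopy, to the rescaled geodesic flow.
\end{lemma}

\begin{proof}
Take normal coordinates on $Q$ centered at the base point of $K$. Identify $P \times \bR$ with $S^*\bR^n$, by sending $(x,p,z)$ to the unit vector $x$ based at $zx-p$. Then $K$ is the zero-section in $\{z = 0\}$, and the Euclidean contact form is $\alpha_1 = \lambda + dz$. It agrees with the Zoll contact form $\alpha_0$ at all points of $K$.

We first make the two forms agree near $K$. Write $(1-u)\alpha_0 + u\alpha_1 = e^{\gamma_u}\alpha_0$. The Reeb field of this form is transverse to $\{z = 0\}$ near $K$. Let $H_u$ be the function which vanishes on $\{z = 0\}$, and whose derivative along that Reeb field is $-\partial_u\gamma_u$. It vanishes to first order along $K$. After cutting off, these contact Hamiltonians generate an isotopy of $S^*Q$ which fixes $K$, and carries $\alpha_0$ to a form $\alpha$ equal to $\alpha_1$ near $K$.

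The Reeb flow of $\alpha$ is $1$-periodic. Since geodesics are simple, orbits starting on $K$ first return to it at time $1$. So for small $c$, the flow-out of $\{z = 0,\, |p|<c\}$ is an embedded tube $\{|p|<c\} \times \bR/\bZ$, on which $\alpha = \lambda + dz$.

Multiply $\alpha$ and the normal coordinates by $C$. The tube becomes $\{|p|<cC\} \times \bR/C\bZ$, and the part of $S^*Q$ over the unit ball is $\{|p|^2 + z^2 \leq 1\}$. Replace this part by the unit cotangent bundle of $\{r \leq 1\} \subset \bR^n_f$. The outcome is a contact form on $S^*L$.

The Euclidean line $\{y\} \times \bR$ has outgoing limit $y$ and incoming limit $a(y)$. Hence, the return map of the section $\{z = -2\}$ in the modified tube is $\Phi$. The return time is $C + w$, where $w$ is independent of $C$, is supported in $\{|p| \leq 1\}$, and satisfies $\Phi^*\lambda = \lambda + dw$. Every orbit in the modified tube meets the section, since no geodesics are trapped. If $t$ is the time elapsed since the last crossing, the contact form is $\lambda + dt$. For large $C$, the substitution $t = C\theta + \nu(\theta)w$ gives the desired identification, with $\beta = \lambda + d(\nu w)$.
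\end{proof}

\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:zoll}]
Set $k = (m')^2$. By Lemmas \ref{th:finite}, \ref{th:scatter} and \ref{th:square}, $T_\Phi$ has a compactly supported untwisting of length $k$. Apply Lemma \ref{th:gray}, with $C$ so large that all supports lie in $\{|p|<cC\}$. Near the edge of the tube, the resulting loop is $R_{kt}$, which is the Reeb flow for time $kCt$. By Lemma \ref{th:tube}, it extends to a positive loop on $S^*L$.

We compute the Maslov index along an orbit outside the tube, and find $k$ times the index of the geodesic flow of $Q$. This is nonzero. Zoll manifolds have finite fundamental group \cite[Chapter 7]{besse}, so Lemma \ref{th:loop} applies.
\end{proof}

Two further consequences are worth recording.
\begin{itemize}
\item For $Q = S^n$, the index is $(m')^2(2n-2)$. This proves the upper bound in Theorem \ref{th:power}(ii).
\item Our automorphism can be implanted into a Weinstein neighbourhood, where it still shifts the grading of $L$. By the argument from Lemma \ref{th:loop}, a Liouville manifold with $2c_1 = 0$ which contains a Lagrangian homotopy $n$-sphere has an element of infinite order in $\pi_0(\Symp^c)$.
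\end{itemize}

\section{A bracket}

The bound for even $n$ requires a closer look at model commutators. Write $\bR^{2d} = \bC \times \bR^{2d-2}$, with points $(z,y)$, where $z = (x_1,p_1)$. Let $\rot_t$ be rotation of $z$ by the angle $2\pi t$.

\begin{lemma} \label{th:rotate}
If $b$ is a model commutator, the loop $\rot_{2t}\, b\, \rot_{2t}^{-1}$, $0 \leq t \leq 1$, is contractible in $\Symp^c(\bR^{2d})$.
\end{lemma}

\begin{proof}
For level-preserving $g$, one can write
\[
T^*g(x_1,p_1,y) = (x_1,\,p_1 + E(x_1,y),\,D_{x_1}(y)),
\]
where each $D_{x_1}$ is symplectic. Replace $E$ by $\epsilon E$ in both factors of \eqref{eq:model}. This yields a compactly supported family $b_\epsilon$, $\epsilon \in [0,1]$, with $b_1 = b$. For $\epsilon>0$, $b_\epsilon$ preserves
\[
\omega_\epsilon = \epsilon^{-1}\omega_{\bC} + \omega_{\bR^{2d-2}}.
\]
Rescaling $z$ identifies these forms and commutes with rotation. So it is enough to contract the loop associated to $b_\epsilon$, through automorphisms of $\omega_\epsilon$, for one small $\epsilon>0$.

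We have $b_0(z,y) = (z,\gamma_z(y))$, for a compactly supported map $\gamma: \bC \rightarrow \Symp^c(\bR^{2d-2})$. Think of $\gamma$ as a based map on $S^2$. Rotating its argument twice gives the image under $\gamma$ of an even element of $\pi_1(\Omega^2S^2,\mathit{id}) \cong \pi_3(S^2)$. The even elements are multiples of the Whitehead square, and Whitehead products vanish in a topological group. Hence, the loop $\rot_{2t}\, b_0\, \rot_{2t}^{-1}$ bounds a disc $(B^0_\zeta)$ of compactly supported diffeomorphisms, which preserve $z$ and are symplectic on each fibre $\{z\} \times \bR^{2d-2}$.

Extend this smoothly to discs $(B^\epsilon_\zeta)$ of compactly supported diffeomorphisms, for small $\epsilon \geq 0$, with boundary values $\rot_{2t}\, b_\epsilon\, \rot_{2t}^{-1}$. Since $B^0_\zeta$ preserves $z$, the term of order $\epsilon$ in $(B_\zeta^\epsilon)^*\omega_{\bC}$ vanishes on the fibres. Therefore
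\[
(B^\epsilon_\zeta)^*\omega_\epsilon = \epsilon^{-1}\omega_{\bC} + \Omega_\zeta + O(\epsilon),
\]
where $\Omega_\zeta$ restricts to $\omega_{\bR^{2d-2}}$ on the fibres. For small $\epsilon$, all convex combinations of this form with $\omega_\epsilon$ are nondegenerate. Apply Moser's argument, choosing compactly supported primitives by a fixed linear operator. This makes the disc symplectic without changing its boundary.
\end{proof}

Let $G' = \Symp^c(P \setminus S^d) \subset G$. For $g \in \tilde{G}$, let $g^{(r)}$ be its conjugate by the dilation $p \mapsto e^rp$, so that supports move outwards as $r$ increases. In this way, an element of $G'$ can be isotoped off any compact subset of $P \setminus S^d$. Hence $\pi_0(G')$ is abelian, and acts trivially on $\pi_1(G')$. We write both groups additively. They are modules over $\pi_0(\Diff^+(S^d))$, by conjugation.

For $g,g' \in G'$, the commutator $[g^{(r)},g']$ is trivial when $|r| \gg 0$. As $r$ runs through $\bR$, it therefore traces out a loop. This defines an equivariant pairing, which is a version of the Browder bracket:
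\begin{equation}
\{\cdot,\cdot\}: \pi_0(G') \times \pi_0(G') \longrightarrow \pi_1(G').
\end{equation}
It has the following properties.
\begin{itemize}
\item It is symmetric. Indeed, conjugating $[g^{(r)},g']$ by dilations deforms it to $[(g')^{(-r)},g]^{-1}$.
\item It is biadditive, by symmetry and the identity $[g,g'g''] = [g,g']\,g'[g,g''](g')^{-1}$.
\item If $b$ is the class of a transplanted model commutator, then
\begin{equation} \label{eq:kill}
\{b,b\} = 0, \qquad 2\{g,b\} = 0 \;\text{ for all $g$}.
\end{equation}
For the first part, use two copies of $b$ supported near different rays. For the second part, note that $\{g,b\}$ is obtained by transplanting along the loop of germs $g^{(r)}\varphi$. Since $P \setminus S^d$ is simply connected, that loop is homotopic to a multiple of $\varphi \circ \rot_t$. Now apply Lemma \ref{th:rotate}.
\end{itemize}

Suppose that $n$ is even, so $S^d \subset \bC^{n/2}$. The lift of the Hopf flow $x \mapsto e^{it}x$ is generated by a Hamiltonian $H$, which Poisson commutes with $|p|$ and satisfies $|H| \leq |p|$. Its time $\pi$ map is $a$. Choose a function $\varrho$ equal to $0$ near $0$ and to $1$ on $[1,\infty)$, with $|r\varrho'(r)|<1/2$. Let $u_t \in \tilde{G}$ be the time $\pi t$ map of
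\begin{equation}
\varrho(|p|)H - \kappa(|p|),
\end{equation}
and set $v = u_1$. Each $u_t$ is the identity near the zero-section. We have $v = \tau$ on $\{|p| \geq 1\}$, so $v \in G'$. Deforming $\varrho$ to the constant $1$ shows that $v$ is isotopic to $\tau$ in $G$. All the $v^{(r)}$ commute, because they are generated by functions of $|p|$ and $H$. Hence $\{v,v\} = 0$.

\begin{lemma} \label{th:four}
For $f \in \pi_0(\Diff^+(S^d))$, the class $o = \{v,f \cdot v\}$ satisfies $4o = 0$. If $f$ has odd order, then $o = 0$.
\end{lemma}

\begin{proof}
Let $F_1,F_2$ be the fibres over two points which are orthogonal for the Hermitian product. On $\{|p| \leq 1\}$, $v$ is a combination of the Hopf flow and of geodesic motion by the distance $\pi|\varrho'H| < \pi/2$. So $F_1 \cap v(F_2) = F_1 \cap \tau(F_2)$, and Lemma \ref{th:local} applies with $U = P \setminus S^d$.

Set $\delta = f \cdot v - v$ and $b = f \cdot \delta - \delta$. For disjointly supported representatives $f_1,f_2$ of $f$, the class $b$ is represented by
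\[
[f_1,[f_2,v]] = f_2\,[f_1,vf_2^{-1}v^{-1}]\,f_2^{-1}.
\]
By Lemma \ref{th:local}, this is the class of a transplanted model commutator. In particular $f \cdot b = b$, and so
\begin{equation} \label{eq:iterate}
f^i \cdot \delta = \delta + ib, \qquad f^i \cdot v = v + i\delta + \tbinom{i}{2}b.
\end{equation}
We have $o = \{v,\delta\}$, and $\{f^i \cdot v,f^i \cdot v\} = 0$ by equivariance. For $i = 1$, this says that $\{\delta,\delta\} = -2o$. For $i = 2$, using \eqref{eq:kill}, it says that
\[
0 = 4o + 4\{\delta,\delta\} + 2\{v+2\delta,b\} + \{b,b\} = -4o.
\]
If $f^m = 1$ with $m$ odd, \eqref{eq:iterate} gives first $mb = 0$ and then $m\delta = 0$. Hence $mo = 0$, and therefore $o = 0$.
\end{proof}

\section{Construction via open books\label{sec:books}}

Let $Y = S^*S^d$, with its contact form $\alpha_Y$. On the end of $T_\mu$, use as coordinates the point $y \in Y$ and $\zeta = (C/|p|)^{1/2}e^{2\pi i\theta}$. There, $\lambda + Cd\theta$ is a positive multiple of $\alpha_Y + |\zeta|^2d\theta$. Adding the binding $Y \times \{0\}$ gives a closed contact manifold $N_\mu$, the open book with monodromy $\mu$ \cite{giroux}. Up to contactomorphism, it depends only on $[\mu] \in \pi_0(G)$.

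Near the binding, a loop from Lemma \ref{th:gray} has the form
\begin{equation} \label{eq:binding}
(y,\zeta) \longmapsto (\partial\Gamma_t^{-1}(y),\, e^{2\pi ikt}c_t(y)\zeta),
\end{equation}
where $\partial\Gamma_t$ is the boundary of the untwisting, and $c_t$ is a smooth positive function. So it extends to a loop of contactomorphisms of $N_\mu$.

Let $L$ be a homotopy sphere. By \cite[Lemma 8.2 and Section 10]{exotic}, $T^*L$ is Weinstein deformation equivalent to the total space of a Lefschetz fibration with fibre $P$ and two critical points. The corresponding twists are $\tau$ and $f\tau f^{-1}$, where $f$ represents $\pm[L]$. The contact boundary of such a total space is the open book of the total monodromy (see \cite{koert} or \cite[Section 2]{brw}). Hence $S^*L \cong N_\mu$, for any $\mu$ isotopic to $\tau f\tau f^{-1}$.

\begin{proof}[Proof of Theorem \ref{th:power}(i)]
Set $u_t' = (fu_tf^{-1})^{(-R)}$ and $v' = u_1'$. Take $R$ so large that $|p|$ is smaller on the support of $v'$ than anywhere on that of $v$. We use $\mu = vv'$ and the path $g_t = u_tu_t'$.

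To identify the loop $\ell$ from Lemma \ref{th:untwist}, consider the family
\[
[(g_t^{(r)})^{-1},\mu^{-1}] \in G, \qquad t \in [0,1],\; r \geq 0.
\]
It equals $\ell_t$ for $r = 0$. It is trivial for $t = 0$, and also for $r \gg 0$, since $g_t$ is the identity near the zero-section. So $\ell$ is homotopic, up to reversal, to the loop obtained by setting $t = 1$ and letting $r \geq 0$ vary. For $r \geq 0$, each of $v^{(r)}$ and $v'$ commutes with all four of the maps $v$, $v'$, $v^{(r)}$, $(v')^{(r)}$. That loop therefore simplifies to $[((v')^{(r)})^{-1},v^{-1}]$, and this expression is trivial for $r \leq 0$. It follows that $\pm[\ell]$ is the image of $\{-f \cdot v,-v\} = o$ in $\pi_1(G)$.

By Lemmas \ref{th:four} and \ref{th:untwist}, there is an untwisting of length $e$, where $e = 1$ if $m$ is odd, and $e = 4$ in general. This gives a loop of contactomorphisms of $N_\mu \cong S^*L$.

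We compute its Maslov index at the binding, using \eqref{eq:binding} and $H^1(Y) = 0$. The boundary of $u_t^{-1}$ is the geodesic flow for time $\pi t$, composed with the inverse Hopf flow. Its square is the product of the full geodesic loop, which has index $2d-2$, and of a loop lifted from $S^d$, which has index $0$. So it has index $d-1$, and the same holds for $(u_t')^{-1}$. The rotation of $\zeta$ contributes $2e$. The total is
\[
2e(d-1) + 2e = e(2n-2).
\]
By Lemma \ref{th:loop}, $k(L)$ divides $e$.
\end{proof}

\section{An obstruction\label{sec:obstruction}}

Let $L$ be a homotopy sphere, with $n$ odd. Attach a Weinstein handle to $M$ along $K$, using the standard parametrization. The result is the plumbing $X$ of $T^*L$ and $T^*S$, where $S \cong S^n$ is $F$ capped off by the core of the handle. For $\chi \in \Symp^K(M)$, we may attach the handle so far out that it also caps off $\chi(F)$. This gives a graded Lagrangian homotopy sphere $S_\chi \subset X$. Its class in $\Theta_n$ is $\pm\vartheta(\chi)$, where
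\[
\vartheta: \Symp^K(M) \longrightarrow \pi_0(\Diff^+(K)) \cong \Theta_n
\]
is given by restriction to $K$. We use two known results.
\begin{itemize}
\item \cite[Theorem 1.1 and Section 2.1]{as}: over any field, a graded Lagrangian homotopy sphere in $X$ is quasi-isomorphic to a twisted complex made of shifted copies of $L$ and $S$, whose differential contains no identity morphisms.
\item \cite[Theorem 1.5]{ps}: take a Liouville manifold of dimension $2n>6$, with a stable complex trivialization of its tangent bundle. Suppose that two exact Lagrangian homology spheres have nullhomotopic stable Gauss maps for that trivialization, and are quasi-isomorphic over $\bZ$. Then their framed bordism classes differ by a multiple of the Hopf element $\eta$.
\end{itemize}

\begin{lemma} \label{th:iso}
If $s(\chi) = 0$, then $S_\chi$ is quasi-isomorphic to $S$ over $\bZ$.
\end{lemma}

\begin{proof}
First work over a field, in a minimal model of the Fukaya category. Grade $L$ and $S$ so that the generator $\varepsilon$ of $\HF^*(L,S)$ has degree $1$. Write $S_\chi$ as a twisted complex $(V \otimes L) \oplus (W \otimes S)$ as above, where $V$ and $W$ are graded vector spaces. All morphisms in its differential have positive degree. Hence, in the complex which computes Floer cohomology with a test object, the differential strictly raises the degree of the Floer-theoretic factor.

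The cocore of the handle misses $L$. It meets each of $S$ and $S_\chi$ in one point, of the same degree. Testing with it shows that $W$ is one-dimensional, and lies in degree $0$.

Next, $\HF^*(L,S_\chi)$ can be computed in $M$, by the maximum principle \cite[Lemma 7.2]{abouzaid-seidel}. Because $s(\chi) = 0$, it is one-dimensional and lies in degree $1$. On the other hand, it is the cohomology of a complex
\[
(V \otimes H^0(L)) \oplus \langle \varepsilon \rangle \oplus (V \otimes H^n(L)),
\]
whose differential goes strictly from left to right. Suppose that $V \neq 0$, with lowest degree $i$ and highest degree $j$. A nonzero element of $V^i \otimes H^0(L)$ is not a coboundary, and its differential can only be a multiple of $\varepsilon$. This forces $i \in \{0,1\}$. A nonzero element of $V^j \otimes H^n(L)$ is a cocycle, and can only be killed by $\varepsilon$. This forces $j+n \in \{1,2\}$, which contradicts $i \leq j$. So $V = 0$, and $S_\chi \cong S$ over every field.

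By universal coefficients, $\HF^0(S,S_\chi;\bZ)$ and $\HF^0(S_\chi,S;\bZ)$ are infinite cyclic, and their generators become isomorphisms modulo every prime. The products of these generators, in either order, are therefore $\pm 1$.
\end{proof}

Choose stable trivializations of $TL$ and $TS$. Their complexifications combine to give a stable trivialization of $TX$, for which $S$ has nullhomotopic Gauss map \cite[Section 2.2]{ps}. Let $\mathcal{G} \subset \Symp^K(M)$ be the subgroup which preserves the restriction of this trivialization to $M$, up to homotopy. It contains $\Symp^c(M)$: since $n$ is odd, $L$ can be pushed off any compact set along a nowhere vanishing one-form.

For $\chi \in \mathcal{G}$, the Gauss maps of $\chi(F)$ and $F$ agree at infinity. They glue to a class $c(\chi) \in \pi_n(U/O)$, which is also the Gauss class of $S_\chi$. The map $c$ is a homomorphism. To see that, note that $\chi$ carries the glued sphere $\chi'(F) \cup F$ to $\chi\chi'(F) \cup \chi(F)$, and preserves its Gauss class.

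Let $\iota$ be the antisymplectic involution of $M$ which multiplies covectors by $-1$. Conjugation by it preserves $\mathcal{G}$, and
\begin{equation} \label{eq:iota}
s(\iota\chi\iota) = -s(\chi), \qquad \vartheta(\iota\chi\iota) = -\vartheta(\chi), \qquad c(\iota\chi\iota) = c(\chi).
\end{equation}
The first equality holds because $\iota$ reverses gradings. The second holds because $\iota|K$ is an orientation-reversing isometry \cite[Lemma 2.2]{exotic}. In the third, two signs cancel: $\iota$ reverses the orientation of $F$, and complex conjugation acts on $\pi_n(U/O)$ by $-1$.

\begin{proof}[Proof of the lower bound in Theorem \ref{th:power}(ii)]
Seidel's automorphism $\rho \in \Symp^K(M)$ is the time $2\pi$ map of a Hamiltonian flow, so it lies in $\mathcal{G}$. It satisfies $s(\rho) = 2n-2$ and $\vartheta(\rho) = \pm 2[L]$ \cite[Section 6]{exotic}. Given $\phi \in \Symp^c(M)$ with $s(\phi) = k(2n-2)$, set
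\[
\chi_0 = \phi^{-1}\rho^k, \qquad \chi = \chi_0\,\iota\chi_0^{-1}\iota.
\]
By \eqref{eq:iota}, we have $s(\chi) = 0$, $c(\chi) = 0$ and $\vartheta(\chi) = \pm 4k[L]$. In view of Lemma \ref{th:iso}, the theorem of Porcelli and Smith applies to $S_\chi$ and $S$. Since $2\eta = 0$, the class $2[S_\chi]$ vanishes in the cokernel of the $J$-homomorphism. By \cite{km}, this means that $8k[L] \in bP_{n+1}$.
\end{proof}

\begin{remark} \label{th:unbounded}
Let $p$ be an odd prime, and $n = 2p^2-5$. The element $\alpha_1\beta_1$ of the stable $n$-stem has order $p$ in the cokernel of $J$ \cite{ravenel}. Since $n \equiv 1$ mod $4$, the group $bP_{n+1}$ has order at most $2$. So by \cite{km}, there is a homotopy sphere $L$ of order $p$ which does not lie in $bP_{n+1}$. Theorem \ref{th:power} then shows that $k(L)$ is $p$ or $p^2$. For instance, the exotic $13$-spheres have $k(L) \in \{3,9\}$, whereas the $10$-spheres of order $3$ have $k(L) = 1$.
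\end{remark}

\end{document}
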